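\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dlog}{dlog}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\title{Every surface over a number field has an abelian cover\\ determined by its cohomology ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every surface over a number field is birationally the quotient, by a finite abelian group, of a surface which is determined up to Galois conjugation by its cohomology ring, and also by its fundamental group and Euler number. A birational version holds in all higher dimensions. We also enlarge any line arrangement to one whose Kummer covers are closed under homotopy equivalence, and deduce that every variety over $\QQ$ is birational to the moduli space of all complex surfaces of some homotopy type.
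\end{abstract}

\section{Introduction}
In 1980, Siu \cite{Siu} proved that a compact ball quotient of dimension at least two is determined among K\"ahler manifolds by its homotopy type, up to complex conjugation. A surface is called \emph{strongly rigid} if only finitely many complex surfaces are homotopy equivalent to it. The list of strongly rigid surfaces of general type in \cite{BC2} is short: quotients of the ball and irreducible quotients of the bidisk, Mostow--Siu surfaces, Beauville surfaces, some Kodaira fibrations, and some Kummer covers of the complete quadrangle, which are negatively curved by Zheng \cite{Zh}.

More generally, a family of surfaces is \emph{closed under homotopy equivalence} if it contains every compact complex surface homotopy equivalent to one of its members. Bauer and Catanese \cite{BC1} established this property for primary Burniat surfaces. Chan and Coughlan \cite{CC} did so for Kulikov surfaces, and asked whether the fundamental group already suffices. Both families consist of abelian covers of the plane branched in lines, and both proofs depend on a special description by hypersurfaces in a product of elliptic curves. In this paper we show that such behaviour is a general feature of abelian covers. It occurs over any surface defined over a number field, and over any line arrangement, once the branch locus is suitably enlarged.

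The paper is organised as follows. In Section \ref{sec!prelim} we collect facts on pencils and Fermat curves, and write down some quadratic relations in the cohomology of a Kummer cover. In Section \ref{sec!key} we prove that these relations are enough to recover rational functions from cohomology classes. Section \ref{sec!homotopy} contains our main result. We write $e$ for the topological Euler number, and $X^\si$ for the conjugate of $X$ by $\si\in\Aut\CC$. Varieties are geometrically irreducible.

\begin{thm}\label{thm!surfaces}
Let $Y$ be a surface defined over a number field. Then $Y$ is birational to $X/G$, where $G\cong(\ZZ/7)^r$ and $X$ is a minimal surface of general type with the following properties. For every compact complex surface $Z$,
\begin{enumerate}
\item[(1)] $H^*(Z,\CC)\cong H^*(X,\CC)$ as graded algebras if and only if $Z\cong X^\si$ for some $\si$;
\item[(2)] if $\pi_1(Z)\cong\pi_1(X)$ and $e(Z)\le e(X)$, then $Z\cong X^\si$ for some $\si$.
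\end{enumerate}
Moreover, $Y$ is dominated by a surface which is the only compact complex surface with its cohomology algebra.
\end{thm}

The surface $X$ is defined over $\overline\QQ$, so it has finitely many conjugates and is strongly rigid. The same construction works in higher dimensions.

\begin{thm}\label{thm!higher}
Let $Y$ be a variety of dimension at least $2$ defined over a number field. There is a smooth projective variety $X$, with $\CC(X)/\CC(Y)$ finite abelian, such that for every compact K\"ahler manifold $Z$,
\begin{enumerate}
\item[(1)] there is a dominant meromorphic map from $Z$ to some $X^\si$ if and only if the subalgebra of $H^*(X,\CC)$ generated by $H^1$ embeds in $H^*(Z,\CC)$ as a graded algebra;
\item[(2)] if $H^*(Z,\ZZ)\cong H^*(X,\ZZ)$ as graded rings, then $Z$ is birational to some $X^\si$.
\end{enumerate}
\end{thm}

In Section \ref{sec!moduli} we turn to families. Write $X(\cA)$ for Hirzebruch's Kummer cover of exponent $7$ of the plane, branched in a line arrangement $\cA$.

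\begin{thm}\label{thm!lines}
Every complex line arrangement is contained in an arrangement $\cA$ with the following property: any compact complex surface homotopy equivalent to $X(\cA)$ is isomorphic to $X(\cA')$, where $\cA'$ has the same intersection lattice as $\cA$.
\end{thm}

The Kulikov surfaces are parametrised by a rational curve. Our last result says that any birational type over $\QQ$ can take its place.

\begin{thm}\label{thm!moduli}
Let $V$ be a variety over $\QQ$. There is a minimal surface of general type $X$ such that the compact complex surfaces homotopy equivalent to $X$ form a single connected component of the moduli space. With its reduced structure, this component is irreducible and birational to $V_\CC$.
\end{thm}

Several ideas come from earlier work. We detect pencils with Catanese's isotropic subspace theorem \cite{Cat}. Bauer and Catanese \cite{BC2} proved that the Kummer covers of the complete quadrangle of exponent at least $4$ are infinitesimally rigid, and suggested using fibrations over Fermat curves for other arrangements. Voisin \cite{Voi} used the cohomology ring to constrain the Hodge structure. Function fields have been reconstructed from Milnor $K$-theory, generic cohomology or Galois groups in \cite{BT}, \cite{To1}, \cite{OAI}, and the configuration of five points on a line plays a role in that subject too, see \cite{To2}. Those invariants involve all open subsets of a variety at once, whereas we use the finite dimensional cohomology of one compact manifold. Finally, Theorem \ref{thm!moduli} encodes equations by incidences in the manner of von Staudt and Mn\"ev, as does Vakil's theorem \cite{Vak} on singularities of moduli spaces.

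\section{Pencils and Fermat curves}\label{sec!prelim}
\subsection{Pencils}
K\"ahler manifolds are compact and connected, and cohomology has complex coefficients unless stated otherwise. A \emph{pencil} on a K\"ahler manifold $Z$ is a surjective morphism $Z\to B$ with connected fibres onto a curve of genus at least $2$. We regard $H^1(B)$ as a subspace of $H^1(Z)$, and $\CC(B)$ as a subfield of the meromorphic function field $\CC(Z)$, in which it is algebraically closed. We use two facts.
\begin{enumerate}
\item[(P1)] A subspace of $H^1(Z)$ of dimension at least $2$ on which the cup product vanishes lies in $H^1(B)$ for some pencil $B$ (\cite{Cat}, Theorem 1.10).
\item[(P2)] A surjective morphism of K\"ahler manifolds is injective on cohomology. Distinct pencils give a surjection $Z\to B_1\times B_2$. Hence $H^1(B_1)\cap H^1(B_2)=0$, $\CC(B_1)\cap\CC(B_2)=\CC$, and the cup product is injective on $H^1(B_1)\otimes H^1(B_2)$.
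\end{enumerate}

\begin{dfn}
A \emph{cup embedding} is an injective linear map $\theta\colon H^1(X)\to H^1(Z)$ such that $\sum a_i\cup b_i=0$ if and only if $\sum\theta a_i\cup\theta b_i=0$.
\end{dfn}

An isomorphism of cohomology algebras gives a bijective cup embedding. So does an isomorphism of fundamental groups, because $H^2(\pi_1(X))\to H^2(X)$ is injective. If $Z\dashrightarrow X$ is a dominant meromorphic map of K\"ahler manifolds, then resolving its indeterminacy shows that the whole subalgebra generated by $H^1(X)$ embeds in $H^*(Z)$.

\begin{lemma}\label{lem!pencils}
Let $\theta\colon H^1(X)\to H^1(Z)$ be a cup embedding, with $X$ and $Z$ K\"ahler. For each pencil $B$ on $X$ there is a unique pencil $B^\theta$ on $Z$ with $\theta H^1(B)\subset H^1(B^\theta)$. Distinct pencils $B$ give distinct pencils $B^\theta$.
\end{lemma}
\begin{proof}
Each nonzero $a\in H^1(B)$ lies in an isotropic plane, so $\theta a$ comes from a unique pencil on $Z$. Given two such classes $a,b$, there is a class in $H^1(B)$ orthogonal to both and proportional to neither, as $\dim H^1(B)\ge4$. Thus $a$ and $b$ give the same pencil. If $B_1\ne B_2$, the products of $\theta H^1(B_1)$ with $\theta H^1(B_2)$ span a space of dimension greater than $1$, so $B_1^\theta\ne B_2^\theta$.
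\end{proof}

\subsection{Fermat functions}
Let $C$ be the Fermat curve $(u_1^7+u_2^7+u_3^7=0)$, of genus $15$, and put
\[I=\{\al\in(\FF_7^*)^3:\al_1+\al_2+\al_3=0\}.\]
Under the diagonal action of $\mu_7^3/\mu_7$ we have $H^1(C)=\bigoplus_{\al\in I}H_\al$, where $H_\al$ is a line with character $\al$. Similarly, a character with four nonzero entries occurs exactly once in $H^2$ of the Fermat surface of degree $7$. See \cite{SK} for these facts.

Let $X$ be a smooth projective variety. A \emph{triad} on $X$ is a nonconstant point $(x_1:x_2:x_3)$ with coordinates in $\CC(X)$ and $x_1+x_2+x_3=0$. We identify a nonconstant function $f$ with the triad $(f:1-f:-1)$. Reordering the entries replaces $f$ by $1-f$, $1/f$, and so on. We call $f$ a \emph{Fermat function} if $f$ and $1-f$ are seventh powers in $\CC(X)$.

A Fermat function defines a morphism $X\to C$, unique up to the group action. Pulling back, we obtain lines $H^f_\al\subset H^1(X)$, and the cup product on their sum $H^f$ is a symplectic form. The Stein factorisation of $X\to C$ is a pencil $B_f$. We say that two functions are \emph{independent} if they are algebraically independent. For Fermat functions $f,g$ this means $B_f\ne B_g$.

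\subsection{Pentagons}\label{sec!pentagons}
The \emph{pentagon} of two independent functions $f,g$ is the set of five triads
\begin{equation}\label{eqn!pentagon}
f,\qquad g,\qquad\frac fg,\qquad\frac{1-f}{1-g},\qquad\frac{f/(f-1)}{g/(g-1)},
\end{equation}
each taken up to reordering. All five are Fermat functions exactly when $f$, $g$, $1-f$, $1-g$, $f-g$ are seventh powers. In that case we call the pair $(f,g)$ \emph{admissible}.

Number the points $g,f,1,0,\infty$ of the projective line from $1$ to $5$. The $p$th triad is the cross ratio of the four points other than $p$, and its entries correspond to the three partitions of those points into pairs. Renumbering the points replaces $(f,g)$ by another pair with the same pentagon, so the whole situation has $\mathfrak S_5$-symmetry.

Omit one triad $m$, and call the others $i,j,k,l$. These four come from the pencils of lines through the vertices of a complete quadrangle: there are linear forms $\ell_{ij}=\ell_{ji}$ such that the entry $jm|kl$ of the triad $i$ is $\pm\ell_{ij}$. When the quadrangle is fixed, we call this the entry $j$. For $m=5$ we have
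\begin{equation}\label{eqn!quadrangle}
\ell_{12}=1,\quad\ell_{13}=f,\quad\ell_{14}=1-f,\quad\ell_{23}=g,\quad\ell_{24}=1-g,\quad\ell_{34}=f-g,
\end{equation}
and the other cases follow by symmetry.

A splitting $ij|kl$ of the vertices has four \emph{sides} $ik,il,jl,jk$, two at each vertex. Let $a=(a_{ik},a_{il},a_{jl},a_{jk})\in\FF_7^4$ have sum zero. For a vertex $p$, let $a^p$ be the triple with sum zero which agrees with $a$ on the two sides at $p$. We call $a$ \emph{good} if all four triples $a^p$ lie in $I$.

\begin{lemma}\label{lem!dirichlet}
In the pentagon of an admissible pair, for every quadrangle, every splitting $ij|kl$ and every good $a$, we have
\begin{equation}\label{eqn!dirichlet}
H^i_{a^i}\cup H^j_{a^j}=H^k_{a^k}\cup H^l_{a^l}\ne0.
\end{equation}
\end{lemma}
\begin{proof}
Both cup products are nonzero by (P2). Since $X$ dominates the Kummer cover $X_0$ of the quadrangle, it suffices to prove equality on $X_0$. There both lines have the same character $\chi$, with exponents $a$ on the sides and $0$ on $\ell_{ij}$ and $\ell_{kl}$.

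The Kummer cover branched in the four sides is the Fermat surface. The corresponding quotient of $X_0$ is its blowup at the points over the four vertices. Each exceptional curve is preserved by the inertia group of a side, on which $\chi$ is nontrivial. So these curves do not contribute to the $\chi$-eigenspace of $H^2(X_0)$, which is therefore a line.
\end{proof}

This is a cohomological form of the identity $B(a,b)B(a+b,c)=B(b,c)B(a,b+c)$ for the beta function.

\section{Recovering functions from the cup product}\label{sec!key}
This section is devoted to the following proposition. We stress that $\theta$ need not respect the Hodge structures, or even the real structures.

\begin{prop}\label{prop!key}
Let $X$ be smooth projective, $Z$ K\"ahler, and $\theta\colon H^1(X)\to H^1(Z)$ a cup embedding. To each function $f$ which belongs to an admissible pair on $X$, one can assign a Fermat function $f^\theta\in\CC(B_f^\theta)$, so that
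\begin{enumerate}
\item[(1)] $(1-f)^\theta=1-f^\theta$ and $(1/f)^\theta=1/f^\theta$;
\item[(2)] $(f/g)^\theta=f^\theta/g^\theta$ for every admissible pair $(f,g)$;
\item[(3)] if $f_1^\theta=f_2^\theta$, then $H^{f_1}\cap H^{f_2}\ne0$.
\end{enumerate}
\end{prop}

Write $M=(\CC(Z)^*/\CC^*)\otimes\QQ$ additively, and let $[u]$ be the class of a function $u$. Since $\CC(Z)^*/\CC^*$ is torsion free, $[u]=0$ only if $u$ is constant.

Fix the pentagon of an admissible pair. By Lemma \ref{lem!pencils} it gives five distinct pencils $B_1,\dots,B_5$ on $Z$. The functions on $B_p$ span a subspace $M_p\subset M$, and
\begin{equation}\label{eqn!disjoint}M_p\cap M_q=0\quad\text{for }p\ne q.\end{equation}
Choose a generator $h^p_\al\in H^1(B_p)$ of each line $\theta H^p_\al$. These classes satisfy the relations \eqref{eqn!dirichlet} up to nonzero constants.

\subsection{A functional equation}
\begin{lemma}\label{lem!functional}
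Let $\tau_1,\dots,\tau_5$ be functions from $I$ to a $\QQ$-vector space. Suppose that for each quadrangle and each splitting $ij|kl$,
\begin{equation}\label{eqn!functional}\tau_i(a^i)+\tau_j(a^j)-\tau_k(a^k)-\tau_l(a^l)\end{equation}
is the same for all good $a$. Then there are constants $c_p$ and a single odd function $\ga$ on $\FF_7^*$ such that
\[\tau_p(\al)=c_p+\ga(\al_1)+\ga(\al_2)+\ga(\al_3).\]
\end{lemma}
\begin{proof}
We may assume that the values lie in $\QQ$. Write
\[a=(z_2-z_1,\ z_3-z_2,\ z_4-z_3,\ z_1-z_4).\]
Then $a$ is good exactly when $z_1,\dots,z_4\in\FF_7$ are distinct, and \eqref{eqn!functional} takes the form $F_1+F_2+F_3+F_4$, where $F_r$ does not involve $z_r$.

Consider functions of three distinct variables in $\FF_7$, modulo sums of functions of two of them. Give this quotient a norm which is invariant under permuting the variables. Fix all variables except $z_r$, and sum \eqref{eqn!functional} over the four possible values of $z_r$. For $s\ne r$, the sum of $F_s$ over these values and the value $z_r=z_s$ depends on only two variables. Hence in the quotient
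\[4F_r=\sum_{s\ne r}F_s|_{z_r=z_s}.\]
Taking $F_r$ of largest norm, we see that all four classes vanish. After averaging over translations of $\FF_7$, we can therefore write $\tau_p(\al)=\sum_P\ga_P(\al_P)$, where $P$ runs over the entries of the triad $p$. Fix such an expression for each $p$.

Now \eqref{eqn!functional} becomes $\sum_{r<s}G_{rs}(z_s-z_r)$. Given distinct $z_1,z_1',z_2,z_2'$, we can choose $z_3,z_4$ among the remaining elements, and we find
\[G_{12}(z_2-z_1)-G_{12}(z_2-z_1')=G_{12}(z_2'-z_1)-G_{12}(z_2'-z_1').\]
Thus $G_{12}(b+c)-G_{12}(b)$ depends only on $c$, wherever it is defined. It is additive in $c\in\FF_7$, and so it is zero. In the same way every $G_{rs}$ is constant.

For the side $ik$, this says that the functions $\ga_P$ of the entries $km|jl$ and $im|jl$ differ by a constant. The fifteen entries are the edges of the Petersen graph, whose vertices are the pairs of indices, and we have just compared any two edges at the vertex $jl$. The graph is connected, so all the $\ga_P$ equal one function $\ga$ up to constants. Finally, $G_{13}$ shows that $\ga(b)+\ga(-b)$ is constant, so we can take $\ga$ odd.
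\end{proof}

\subsection{Hodge types}
\begin{lemma}\label{lem!types}
There is an $\eps\in\FF_7^*$ such that $h^p_{\eps\al}$ is a holomorphic form whenever $\al$ is a triple of positive integers with sum $7$. This condition for any single $p$ determines $\eps$.
\end{lemma}
\begin{proof}
Let $\tau_p^+(\al)$ and $\tau^-_p(\al)$ be the largest and smallest $t\in\{0,1\}$ for which $h^p_\al$ has a nonzero component of type $(t,1-t)$. By (P2), the highest Hodge component of $h^i_\al\cup h^j_\be$ is the product of the highest components, and likewise for the lowest. Thus Lemma \ref{lem!functional} applies to both $\tau^+$ and $\tau^-$.

Suppose some $\tau_p^+$ is constant. Then all five are constant. The cup product is symplectic on $\theta H^p$ and zero on $H^{0,1}(B_p)$, so the $(1,0)$-parts $\eta^p_\al$ of the $h^p_\al$ span a space of dimension at least $15$. Hence $\tau_p^+=1$, which means that every $\eta^p_\al$ is nonzero. These holomorphic forms satisfy \eqref{eqn!dirichlet}. So for fixed $\be\in I$, Lemma \ref{lem!functional} applies to the functions $\al\mapsto[\eta^p_\al/\eta^p_\be]\in M_p$, and shows that they are independent of $p$. They vanish by \eqref{eqn!disjoint}. Then the $\eta^p_\al$ span a line, which is a contradiction. Using the conjugates of the $(0,1)$-parts, we see that $\tau^-_p$ is not constant either.

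A constant plus an odd function can have image $\{0,1\}$ only if the constant is $\frac12$. Thus $\tau_p^\pm(\al)+\tau_p^\pm(-\al)=1$. Since $\tau_p^-\le\tau_p^+$, we get $\tau^-_p=\tau^+_p$, so each $h^p_\al$ has pure type.

Let $\ga$ be the odd function associated with $\tau^+$. Then
\[o(z_1,z_2,z_3)=\ga(z_2-z_1)+\ga(z_3-z_2)+\ga(z_1-z_3)\]
is alternating, takes the values $\pm\frac12$ on distinct triples, and satisfies
\[o(z_1,z_2,z_3)+o(z_1,z_3,z_4)=o(z_1,z_2,z_4)+o(z_2,z_3,z_4).\]
If both terms on the left are positive then so are both terms on the right. Hence the condition $o>0$ defines a cyclic order on $\FF_7$. It is invariant under translation, so its successor map is $z\mapsto z+\eps$ for a unique $\eps$. This $\eps$ has the required properties.
\end{proof}

From now on $\al$ denotes a triple of positive integers with sum $7$, and $\omega^p_\al=h^p_{\eps\al}$. For each $p$ these are linearly independent holomorphic forms on $B_p$. Writing $\ee_j$ for the standard basis vectors, we put
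\[\omega^p_j=\omega^p_{(2,2,2)+\ee_j},\qquad u^p_{jk}=\omega^p_j/\omega^p_k\in\CC(B_p),\qquad\la^p_{jk}=[u^p_{jk}].\]
The functions $u^p_{jk}$ with $j\ne k$ are nonconstant.

\subsection{The Fermat equation}
Fix a quadrangle in our pentagon.

\begin{lemma}\label{lem!monomial}
Let $\be$ be a positive triple with sum $6$, whose entry other than $j,k$ is at least $2$. Then $[\omega^p_{\be+\ee_j}/\omega^p_{\be+\ee_k}]=\la^p_{jk}$. Moreover, there are functions $U_{ij}=U_{ji}$ on $Z$ whose classes $L_{ij}$ satisfy $\la^i_{jk}=L_{ij}-L_{ik}$.
\end{lemma}
\begin{proof}
Choose a splitting $ij|kl$. For a positive quadruple $a$ with sum $7$, the form $\Phi(a)=\omega^i_{a^i}\wedge\omega^j_{a^j}$ is a nonzero constant multiple of $\omega^k_{a^k}\wedge\omega^l_{a^l}$. Let $p$ be a vertex with sides $s,t$, and let $b$ be a positive quadruple with sum $6$. Then
\[D_p(b):=[\Phi(b+\ee_s)/\Phi(b+\ee_t)]=[\omega^p_{\be+\ee_s}/\omega^p_{\be+\ee_t}]\in M_p,\]
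where $\be=(b_s,b_t,6-b_s-b_t)$. If $q$ is another vertex, with sides $s',t'$, and $c$ is positive with sum $5$, then
\[D_p(c+\ee_{s'})-D_p(c+\ee_{t'})=D_q(c+\ee_s)-D_q(c+\ee_t)\in M_p\cap M_q=0.\]
So $D_p(b)$ does not change when we move a unit between the two sides at any $q\ne p$. Such moves connect all the quadruples $b$, and so $D_p$ is constant. Varying the splitting, we obtain the first assertion. Summing the $D_p(b)$ around the four sides gives
\begin{equation}\label{eqn!equator}\la^i_{kl}+\la^l_{ij}+\la^j_{lk}+\la^k_{ji}=0.\end{equation}

View the six pairs $ij$ as the vertices of an octahedron, and $\la$ as the $1$-cochain with value $\la^i_{jk}$ on the edge from $ik$ to $ij$. By definition, its coboundary vanishes on the four faces $\{ij,ik,il\}$. Let $\delta_l$ be the value of the coboundary on the face $\{ij,jk,ik\}$, oriented outwards. Equation \eqref{eqn!equator} is the sum around an equator, so it says that $\delta_k+\delta_l=0$. This holds for all $k\ne l$, and hence every $\delta_l$ is zero. Thus $\la$ is a cocycle on the sphere with values in $\CC(Z)^*/\CC^*$, and so it is a coboundary.
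\end{proof}

For a nonzero meromorphic $1$-form $\omega$ on $B_i$, put $[\omega]_i=\frac13\sum_{j\ne i}[\omega/\omega^i_j]\in M_i$. Let
\[t^i_l=[\dlog u^i_{jk}]_i,\]
where $i,j,k,l$ are the four vertices in any order.

\begin{lemma}\label{lem!fermat}
We have $t^k_l-t^k_j=7\la^k_{lj}$ and $t^k_i+t^k_j+t^k_l=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem!monomial}, each product $u^i_{jk}u^j_{ki}u^k_{ij}$ is constant. Therefore
\begin{equation}\label{eqn!triangle}\dlog u^i_{jk}+\dlog u^j_{ki}+\dlog u^k_{ij}=0.\end{equation}
In particular the $1$-forms on the four curves span a space of dimension $2$ over $\CC(Z)$. Let $\Theta$ generate its second exterior power. There are elements $w_{ij}=w_{ji}\in M$ such that
\[[(\omega\wedge\omega')/\Theta]=[\omega]_i+[\omega']_j+w_{ij}\]
for all nonzero forms $\omega$ on $B_i$ and $\omega'$ on $B_j$.

By Lemma \ref{lem!monomial}, $[\omega^i_\al]_i=\sum_{j\ne i}(\al_j-\frac73)L_{ij}$ whenever $\al$ is a permutation of $(2,2,3)$ or $(1,2,4)$. Substitute this into \eqref{eqn!dirichlet} for $a=(2,2,2,1)$. The terms from the sides cancel, and since $a^i_j+a^j_i=7$ we are left with
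\begin{equation}\label{eqn!w}w_{ij}+\tfrac73L_{ij}=w_{kl}+\tfrac73L_{kl}.\end{equation}

Next, wedging \eqref{eqn!triangle} with its first term gives $t^j_l+w_{ij}=t^k_l+w_{ik}$. Exchanging $i$ and $l$ gives $t^j_i+w_{jl}=t^k_i+w_{kl}$. We add these two equations, and eliminate the $w$'s using \eqref{eqn!w} for the splittings $ij|kl$ and $ik|jl$. The result is
\[t^j_l+t^j_i-\tfrac73(L_{jl}+L_{ji}-2L_{jk})=t^k_l+t^k_i-\tfrac73(L_{kl}+L_{ki}-2L_{kj}).\]
The left side lies in $M_j$ and the right side in $M_k$, so both vanish. Thus
\[t^k_l+t^k_i=\tfrac73(L_{kl}+L_{ki}-2L_{kj})\]
for every ordering of $i,j,l$. The difference of two of these three equations gives the first formula, and the sum of all three gives the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop!key}]
By Lemma \ref{lem!types}, the three forms $\omega_1,\omega_2,\omega_3$ attached to the triad $f$ are independent of the choice of pentagon, up to constants. With $u_{jk}=\omega_j/\omega_k$, define $f^\theta$ to be the triad
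\[(\dlog u_{23}:\dlog u_{31}:\dlog u_{12}).\]
The entries have sum zero. By Lemma \ref{lem!fermat}, the ratio of the $j$th entry to the $k$th is a constant times $u_{jk}^7$. Thus $f^\theta$ is a Fermat function on $B_f^\theta$. The definition is compatible with reordering, which gives (1).

For (2), use the quadrangle \eqref{eqn!quadrangle} and normalise $U_{12}=1$. The entries of the new triad $i$ are nonzero constant multiples of the $U_{ij}^7$. The triads $1$ and $2$ show that $U_{13}^7,U_{14}^7,U_{23}^7,U_{24}^7$ are constant multiples of $f^\theta,1-f^\theta,g^\theta,1-g^\theta$. The triads $3$ and $4$ then show that $U_{34}^7$ is a linear combination of $f^\theta,g^\theta$, and also of $1-f^\theta,1-g^\theta$. Since $1,f^\theta,g^\theta$ are linearly independent, $U_{34}^7$ is a multiple of $f^\theta-g^\theta$. Hence the triad $(f:g-f:-g)$ is sent to $(f^\theta:g^\theta-f^\theta:-g^\theta)$, which is (2).

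Finally, $f^\theta$ determines its pencil, and it determines the $u_{jk}$ up to constants. By the second formula of Lemma \ref{lem!fermat}, the cubic differential $\omega_1\omega_2\omega_3$ is a constant multiple of $\dlog u_{23}\dlog u_{31}\dlog u_{12}$. So $f^\theta$ determines the line $\CC\omega_1\subset\theta H^f$. This proves (3).
\end{proof}

\section{Cohomology rings and fundamental groups}\label{sec!homotopy}
In this section we prove Theorems \ref{thm!surfaces} and \ref{thm!higher}. We first show that a function field is encoded by finitely many of the relations in Proposition \ref{prop!key}.

\subsection{Presenting a field by pentagons}\label{sec!present}
Let $Y$ have dimension $n\ge2$ over the number field $k=\QQ(\kappa)\subset\CC$. Put $K=k(Y)$ and $K^\circ=K\smallsetminus k$. Fix a finite set $T\subset K^\circ$ generating $K$ over $\QQ$, which contains a transcendence basis $x_1=x,x_2=y,\dots,x_n$, and also $\kappa x$ and $x-1$.

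A \emph{monomial} is an element $w=x^py^q$ with $p,q\in\ZZ$. Given $a\in K^*$ and $b\in K^\circ$, the functions $aw$ and $b$ are independent unless $\dlog(aw)\wedge db=0$, and this confines $(p,q)$ to an affine line. Thus a general monomial satisfies any finite number of such independence conditions.

We also note how to subtract. For distinct $a,b\in K^*$,
\begin{equation}\label{eqn!subtract}a-b=a(1-b/a)\qquad\text{and}\qquad a-b=(a-ax)-(b-ax).\end{equation}
We use the first formula if $b/a$ is nonconstant. If $b/a$ is constant, then each of the three subtractions in the second formula has nonconstant ratio.

\begin{lemma}\label{lem!generate}
Every element of $K^\circ$ is obtained from $T$ by repeatedly forming $1-f$, $1/f$, and quotients $f/g$ of independent elements.
\end{lemma}
\begin{proof}
Let $N$ be the set of elements so obtained. It is closed under products of independent elements, so it contains all monomials except $1$. Let $K'$ be the set of $a\in K^*$ such that $aw\in N$ for some monomial $w$. For such $a$, we have $aw\in N$ for a general monomial $w$. It follows that $K'$ is a group and that $K'\cap K^\circ=N$. By \eqref{eqn!subtract}, $K'\cup\{0\}$ is a field. It contains $T$, so it is $K$.
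\end{proof}

\begin{lemma}\label{lem!extend}
Let $R$ be a commutative $\QQ$-algebra, and suppose that $\iota\colon K^\circ\to R^*$ satisfies
\begin{equation}\label{eqn!relations}
\iota(1-f)=1-\iota(f),\qquad\iota(1/f)=1/\iota(f),\qquad\iota(f/g)=\iota(f)/\iota(g)
\end{equation}
for all independent $f,g$. Then $\iota$ extends to a ring homomorphism $K\to R$.
\end{lemma}
\begin{proof}
For $a\in K^*$, choose $g$ with $g,ag\in K^\circ$, and consider $\iota(ag)/\iota(g)$. For a general monomial $w$, the function $w/g$ is independent of $g$ and of $ag$, so this ratio equals $\iota(aw)/\iota(w)$. It therefore does not depend on $g$, and it defines a group homomorphism $K^*\to R^*$ extending $\iota$. By \eqref{eqn!subtract}, this homomorphism respects differences of distinct nonzero elements. It is a ring homomorphism once we send $0$ to $0$.
\end{proof}

Let $\Pi$ be a finite set of pentagons in $K$, and let $S$ be the set of functions given by all orderings of their triads. The \emph{relations of $\Pi$} are the equations \eqref{eqn!relations} for the pairs $(f,g)$ whose pentagon is in $\Pi$.

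\begin{dfn}
We say that $\Pi$ is \emph{complete} if $T\subset S$ and
\begin{enumerate}
\item[(a)] the relations of $\Pi$ imply that the $\iota(t)$, $t\in T$, satisfy all polynomial equations over $\QQ$ which hold among the elements of $T$;
\item[(b)] $\Pi$ can be ordered so that each pentagon has two triads which belong to $T$ or to earlier pentagons.
\end{enumerate}
\end{dfn}

\begin{lemma}\label{lem!complete}
Complete sets exist. If $\Pi$ is complete, then any map $\iota\colon S\to\CC(Z)^*$ satisfying the relations of $\Pi$ extends to a ring homomorphism on $\QQ[S]\subset K$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem!extend} to the $\QQ$-algebra with generators $\iota(f)^{\pm1}$, $f\in K^\circ$, and defining relations \eqref{eqn!relations}. Every equation among the elements of $T$ holds there. The ideal of these equations is finitely generated, so they all follow from finitely many defining relations. This gives (a). For each pentagon chosen so far, use Lemma \ref{lem!generate} to derive two of its triads from $T$, and insert before it the pentagons of the quotients used on the way. This gives (b).

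By (a), $\iota|_T$ extends to $\QQ[T]$. Any two triads of a pentagon can be taken as $f$ and $g$ in \eqref{eqn!pentagon}. The other three are then quotients of pairs with that same pentagon. By (b), we therefore reach $\QQ[S]$ by successively inverting elements of $S$. Their images are nonzero, so the homomorphism extends at each step, and it agrees with $\iota$ by \eqref{eqn!relations}.
\end{proof}

\subsection{The abelian cover}
Let $\Pi$ be complete, and let $X$ be a smooth projective model, defined over $\overline\QQ$, of
\[\CC(Y)\bigl(f^{1/7}:f\in S\bigr).\]
This is a Galois extension of $\CC(Y)$ with group $G\cong(\ZZ/7)^r$. Every pair whose pentagon lies in $\Pi$ is admissible on $X$. In this paragraph $B_i$ denotes the pencil of $x_i$ on $X$, and $F_i\in H^2(X,\ZZ)$ the class of its fibre.

\begin{prop}\label{prop!map}
Let $Z$ be K\"ahler and $\theta\colon H^1(X)\to H^1(Z)$ a cup embedding. Suppose that $Z\to\prod_{i=1}^nB_i^\theta$ is surjective, which is automatic if $n=2$. Then for some $\si$ there is a dominant meromorphic map $\psi\colon Z\dashrightarrow X^\si$ with $\psi^*x_i^\si=x_i^\theta$.
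\end{prop}
\begin{proof}
The assertion about $n=2$ follows from Lemma \ref{lem!pencils} and (P2). By Proposition \ref{prop!key} and Lemma \ref{lem!complete}, the map $f\mapsto f^\theta$ extends to a homomorphism $\QQ[S]\to\CC(Z)$. The ring $\QQ[S]$ contains $\kappa=\kappa x/x$, and hence $k$. The image of $k$ is algebraic over $\QQ$, so it consists of constants. Extend the resulting embedding $k\to\CC$ to $\si\in\Aut\CC$. We obtain a homomorphism of $\CC$-algebras
\[\QQ[S]\otimes_{k,\si}\CC\longrightarrow\CC(Z).\]
The source is a domain of dimension $n$ with fraction field $\CC(Y^\si)$. The $x_i^\theta$ are algebraically independent by hypothesis, so the map is injective. Each $f^\theta$ is a seventh power, so the embedding of $\CC(Y^\si)$ extends to $\CC(X^\si)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm!higher}]
The graded algebras $H^*(X)$ and $H^*(X^\si)$ are isomorphic, by comparison with \'etale cohomology. So a dominant map to $X^\si$ gives an embedding as in (1). Conversely, such an embedding $\theta$ restricts to a cup embedding. Each $F_i$ is a product of two classes in $H^1(B_i)$, so $\theta F_i$ is a multiple of the fibre class of $B_i^\theta$. Since $F_1\cdots F_n\ne0$, the map $Z\to\prod B_i^\theta$ is surjective. Now Proposition \ref{prop!map} proves (1).

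Suppose $\theta$ is an isomorphism of integral cohomology rings, so that $\dim Z=n$. Applying Lemma \ref{lem!pencils} to $\theta^{-1}$ as well, we find $\theta H^1(B_i)=H^1(B_i^\theta)$. For a pencil, $H^1(B,\ZZ)$ is a primitive sublattice, and the fibre class generates the group spanned by its cup products. So $\theta F_i$ is the fibre class of $B_i^\theta$ up to sign. Hence $Z\to\prod B_i^\theta$ has the same degree as $X\to\prod B_i$, and as $X^\si\to\prod B_i^\si$. The map $\psi$ induces finite morphisms $B_i^\theta\to B_i^\si$. These are isomorphisms, because the two curves have the same genus, which is at least $2$. Thus $\psi$ has degree $1$, proving (2).
\end{proof}

\subsection{The case of surfaces}
Neither the complex cohomology algebra nor the fundamental group gives us these degrees directly. For surfaces we use Chern numbers instead.

\begin{lemma}\label{lem!degree}
Let $X$ be a minimal surface of general type with $2K_X^2>3e(X)$. If a compact complex surface $Z$ dominates $X$ and $e(Z)\le e(X)$, then $Z\cong X$.
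\end{lemma}
\begin{proof}
Let $d$ be the degree of the map, and let $Z_0$ be the minimal model of $Z$, which is of general type. By the Bogomolov--Miyaoka--Yau inequality,
\[dK_X^2\le K_{Z_0}^2\le3e(Z_0)\le3e(X)<2K_X^2.\]
So $d=1$ and $Z$ is a blowup of $X$. The Euler numbers force $Z\cong X$.
\end{proof}

\begin{lemma}\label{lem!slope}
If $n=2$, there is a complete set $\Pi$ for which the minimal model $X$ is of general type with $2K_X^2>3e(X)$.
\end{lemma}
\begin{proof}
For an integer $c$, let $P_c$ and $Q_c$ be the pentagons of $(x-c,y-c)$ and $(x-c-1,y-c)$. Append
\[P_0,Q_0,P_1,Q_1,\dots,Q_{N-2},P_{N-1}\]
to a fixed complete set. The result is complete. Indeed, $P_0$ and $Q_0$ have two triads in $T$. The pentagon $P_{c+1}$ shares $x-c-1$ with $Q_c$ and $\frac{x-c-1}{y-c-1}$ with $P_c$. The pentagon $Q_{c+1}$ shares $y-c-1$ with $P_{c+1}$ and $\frac{x-c-2}{y-c-1}$ with $Q_c$.

The new pentagons adjoin the seventh roots of $x-y$, of $x-y-1$, and of $x-c$, $y-c$ for $0\le c\le N$. Thus $\CC(X)$ is a compositum of $\CC(W)$ and $\CC(B\times B)$. Here $q\colon W\to\PP^1\times\PP^1$ is a generically finite morphism from a smooth projective surface which does not depend on $N$, and $B\to\PP^1$ is the Kummer cover branched at $0,\dots,N,\infty$. If $B$ has degree $\nu$ and genus $g$, then $g-1=\nu(3N-1)/7$. Let $\delta$ be the degree of $\rho\colon X\to B\times B$. For large $N$, the surface $X$ is of general type and
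\[K_X^2\ge8\delta(g-1)^2.\]

The fibre product of $W$ and $B\times B$ over $\PP^1\times\PP^1$ is reduced and Gorenstein, and $X$ is birational to one of its components. By the trace map and flat base change, $\rho_*\omega_X\otimes\omega_{B\times B}^{-1}$ embeds in the pullback of $q_*\omega_{W/\PP^1\times\PP^1}$. The latter sheaf is torsion free, so it embeds in a sum of copies of $\Oh(m,m)$, for some $m>0$ independent of $N$. As $\rho_*\omega_X$ has rank $\delta$, we may project injectively to $\delta$ of the summands. Therefore
\[\chi(\Oh_X)\le p_g(X)\le\delta(g-1+m\nu)^2=(1+o(1))\,\delta(g-1)^2\]
as $N\to\infty$. Noether's formula gives $e(X)\le(4+o(1))\,\delta(g-1)^2$, and the lemma follows for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm!surfaces}]
Take $X$ as in Lemma \ref{lem!slope}. It is minimal, so $G$ acts on it, and $X/G$ is birational to $Y$. We have seen that its conjugates have isomorphic cohomology algebras. Conversely, suppose that $H^*(Z)\cong H^*(X)$, or that $Z$ is as in (2). Then $e(Z)\le e(X)$, and there is a bijective cup embedding $H^1(X)\to H^1(Z)$. In particular $b_1(Z)$ is even, so $Z$ is K\"ahler (\cite{BHPV}, Theorem IV.3.1). By Proposition \ref{prop!map}, $Z$ dominates some $X^\si$, and $Z\cong X^\si$ by Lemma \ref{lem!degree}.

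If $k=\QQ$, all conjugates of $X$ have the same function field, so they are isomorphic to $X$. For the last assertion, it is therefore enough to dominate $Y$ by a surface defined over $\QQ$. We may assume that $Y$ is smooth and projective. Its Weil restriction to $\QQ$ is geometrically the product of its conjugates. A general complete intersection surface of very ample divisors over $\QQ$ in this product dominates each factor.
\end{proof}

\section{Line arrangements and moduli spaces}\label{sec!moduli}
\subsection{Grid arrangements}
\begin{dfn}
Let $A\subset\CC$ be a finite set containing $0$ and $1$. A \emph{grid arrangement} $\cA$ on $A$ consists of the line at infinity, the lines $x=a$ and $y=a$ for $a\in A$, and finitely many \emph{oblique} lines (neither horizontal nor vertical), including $x=y$. We require that each oblique line contains at least two points of $A\times A$, and that any two oblique lines meet in a point of $A\times A$.

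A \emph{specialisation} of $\cA$ is a grid arrangement $\cA'$ on a set $A'$, together with a bijection $a\mapsto a'$ fixing $0,1$ and a bijection $\ell\mapsto\ell'$ of oblique lines, such that $(a,b)\in\ell$ implies $(a',b')\in\ell'$. It is a \emph{realisation} if the converse implication holds too.
\end{dfn}

A realisation has the same intersection lattice as $\cA$. Every arrangement is contained in a grid arrangement. To see this, choose general coordinates and add the line $x=y$. Then let $A$ contain $0$, $1$, the coordinates of all intersection points, and the coordinates of two points on each line.

Suppose $\cA$ has $d$ lines and $t_r$ points of multiplicity $r$. Call a point \emph{multiple} if $r\ge3$, and let $Y(\cA)$ be the blowup of the plane at the multiple points. The Kummer cover $X(\cA)$ is the normalisation of $Y(\cA)$ in the field generated by the seventh roots of the affine equations of the lines. By \cite{Hir}, it is a smooth $(\ZZ/7)^{d-1}$-cover, branched in the total transform of $\cA$, with
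\begin{equation}\label{eqn!chern}
\begin{split}
K^2/7^{d-3}&=(6d-21)^2-\sum_{r\ge3}(6r-13)^2t_r,\\
e/7^{d-3}&=147-84d+36t_2+\sum_{r\ge3}(36r-35)t_r.
\end{split}
\end{equation}

\begin{lemma}\label{lem!gridslope}
If $\cA$ is a grid arrangement, then $X(\cA)$ is minimal of general type, and $2K^2>3e$.
\end{lemma}
\begin{proof}
Any three concurrent lines of $\cA$ give a morphism to the Fermat curve. No curve is contracted by all these morphisms, since the multiple points are not collinear and each exceptional curve is horizontal for its own point. So $X(\cA)$ contains no rational curves. It dominates $C\times C$, and hence it is minimal of general type.

Using $d(d-1)=\sum r(r-1)t_r$ in \eqref{eqn!chern}, we get
\[(2K^2-3e)/7^{d-3}=441-180d+36t_2+\sum_{r\ge3}(132r-233)t_r.\]
Let $N=|A|\ge2$ and let $s\ge1$ be the number of oblique lines, so that $d=2N+s+1$. There are two points of multiplicity $N+1$ at infinity. A point of $A\times A$ on $j\ge1$ oblique lines contributes $132j+31$. There are at least $N$ such points, and the sum of the numbers $j$ is at least $N+2(s-1)$. So the right side is at least $67N+84s-205>0$.
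\end{proof}

\subsection{Closure under homotopy equivalence}
\begin{lemma}\label{lem!grid}
Let $\cA$ be a grid arrangement, $Z$ a K\"ahler surface, and $\theta\colon H^1(X(\cA))\to H^1(Z)$ a cup embedding. Then there is a specialisation $\cA'$ and a dominant map $Z\dashrightarrow X(\cA')$ under which $x,y$ pull back to $x^\theta,y^\theta$.
\end{lemma}
\begin{proof}
For distinct $a,b\in A$, the functions $f=\frac{x-a}{b-a}$ and $g=\frac{y-a}{b-a}$ form an admissible pair. Writing $w_a=\frac{x-a}{y-a}$, we have $f/g=w_a$ and $(1-f)/(1-g)=w_b$. Define $a'\in\CC(Z)$ by
\[w_a^\theta=\frac{x^\theta-a'}{y^\theta-a'}.\]
By Proposition \ref{prop!key}, $f^\theta/g^\theta=w_a^\theta$ and $(1-f^\theta)/(1-g^\theta)=w_b^\theta$. In particular $0'=0$, $1'=1$ and $a'\ne b'$. Solving these two equations gives
\begin{equation}\label{eqn!linear}
\Bigl(\frac{x-a}{b-a}\Bigr)^\theta=\frac{x^\theta-a'}{b'-a'},\qquad\Bigl(\frac{y-a}{b-a}\Bigr)^\theta=\frac{y^\theta-a'}{b'-a'}.
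\end{equation}
Taking $a=0$, we see that $b'\in\CC(B_x^\theta)\cap\CC(B_y^\theta)=\CC$. This defines $A'$.

Let $\ell$ be an oblique line through the grid points $(a_1,b_1)$ and $(a_2,b_2)$. The pair $f=\frac{x-a_1}{a_2-a_1}$, $g=\frac{y-b_1}{b_2-b_1}$ is admissible, because $f-g$ is an equation of $\ell$. The quotient $h=f/g$ does not depend on the second point, and \eqref{eqn!linear} gives
\[h^\theta=\frac{b_2'-b_1'}{a_2'-a_1'}\cdot\frac{x^\theta-a_1'}{y^\theta-b_1'}.\]
Hence the images of all grid points of $\ell$ lie on one oblique line $\ell'$. Its equation, evaluated at $(x^\theta,y^\theta)$, is $f^\theta-g^\theta=-g^\theta(1-h^\theta)$, which is a seventh power.

Suppose $\ell_1\ne\ell_2$ but $\ell_1'=\ell_2'$. Take $(a_1,b_1)=\ell_1\cap\ell_2$. The two quotients satisfy $h_1^\theta=h_2^\theta$, so $H^{h_1}\cap H^{h_2}\ne0$ by Proposition \ref{prop!key}(3). This is impossible, because the inertia group of $\ell_1$ acts trivially on $H^{h_2}$ and has no invariants in $H^{h_1}$.

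Thus we have a specialisation $\cA'$. The functions $x^\theta,y^\theta$ are independent, and the equations of all lines of $\cA'$ become seventh powers in $\CC(Z)$. This gives the map.
\end{proof}

The next statement contains Theorem \ref{thm!lines}.

\begin{thm}\label{thm!grid}
Let $\cA$ be a grid arrangement, $X=X(\cA)$, and $Z$ a compact complex surface. Suppose that $H^*(Z)\cong H^*(X)$ as graded algebras, or that $\pi_1(Z)\cong\pi_1(X)$ and $e(Z)\le e(X)$. Then $Z\cong X(\cA')$ for a realisation $\cA'$ of $\cA$.
\end{thm}
\begin{proof}
As before, $Z$ is K\"ahler and we have a bijective cup embedding $\theta$. Lemma \ref{lem!grid} gives a specialisation $\cA'$ and a dominant map $\psi\colon Z\dashrightarrow X(\cA')$. Applying the lemma again to $\theta^{-1}\psi^*$, we obtain a specialisation $\cA''$ of $\cA'$ and a dominant map $\varphi\colon X\dashrightarrow X(\cA'')$. Following the pencils through $\psi^*$ and $\theta^{-1}$, we have $\varphi^*x\in\CC(B_x)$ and $\varphi^*y\in\CC(B_y)$.

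For any grid arrangement, $B_x$ and $B_y$ are the Kummer covers of $\PP^1$ branched at $A\cup\{\infty\}$. The map to $B_x\times B_y$ has degree $7^s$, where $s$ is the number of oblique lines. So $\varphi$ induces maps between base curves of equal genus, and these are isomorphisms. Comparing degrees, we see that $\varphi$ is birational, and hence an isomorphism.

By \eqref{eqn!chern}, any new incidence in $\cA''$ would decrease $K^2$. So there is none, and therefore $\cA'$ is a realisation. Then $e(X(\cA'))=e(X)\ge e(Z)$, and Lemmas \ref{lem!degree} and \ref{lem!gridslope} give $Z\cong X(\cA')$.
\end{proof}

\subsection{Moduli spaces of any birational type}
In this paragraph we prove Theorem \ref{thm!moduli}. If $V$ is a point, take the complete quadrangle, which is the grid arrangement on $\{0,1\}$ with one oblique line. Otherwise put $k=\QQ(V)$. Choose nonconstant generators $v_1,\dots,v_r$ of $k$, such that the list is stable under $v\mapsto1-v$ and the cosets $v_j^{\pm1}\QQ^*$ are all distinct. This can be arranged by translating any set of generators by general rational numbers, and then adding the elements $1-v$.

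\subsubsection{The arrangement}
There is a finite set $A_0\subset k^*$, stable under inversion and containing $\pm1$, $\pm2$ and the $v_j$, with the following two properties.
\begin{enumerate}
\item[(i)] Every map $A_0\to\CC^*$ which respects the relations $ab=c$ and $a+b=1$ holding in $A_0$ extends to a homomorphism $\QQ[A_0]\to\CC$.
\item[(ii)] The only automorphism of $k$ preserving $A_0$ is the identity.
\end{enumerate}

For (i) we argue as in Section \ref{sec!present}. A map on $k^*$ which respects all such relations is a ring homomorphism, because $a-b=a(1-b/a)$. So finitely many of the relations imply the equations among the $v_j$. We take the elements occurring in them, together with all the steps needed to derive those elements from the $v_j$ by products, inverses and $a\mapsto1-a$.

For (ii), add the elements $(2^iv_j)^{\pm1}$ for $1\le i\le m_j$, which preserves (i). For suitable large $m_j$, the number of elements of $A_0$ in a coset of $\QQ^*$ singles out the pair of cosets $v_j^{\pm1}\QQ^*$. An automorphism preserving $A_0$ then sends each $v_j$ to a rational multiple of $v_j^{\pm1}$. For transcendental $v$, the equation $cv^{\pm1}+c'(1-v)^{\pm1}=1$ forces both exponents and both coefficients to be $1$. So the automorphism fixes every $v_j$.

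Let $\cA$ be the grid arrangement over $k$ with oblique lines
\[x+y=1\qquad\text{and}\qquad y=ax\quad(a\in A_0,\ a\ne-1),\]
where $A$ consists of $0$, $A_0$ and the elements $\frac1{1+a}$, $\frac a{1+a}$ for these $a$. A homomorphism $u\colon\QQ[A]\to\CC$ gives a realisation $\cA_u$ provided that it lies in a certain dense open subset $U\subset\operatorname{Spec}\QQ[A]$. This $U$ is birational to $V$.

Every realisation arises in this way. Indeed, in a realisation the line $y=ax$ becomes $y=a'x$, and the line $x+y=1$ is unchanged. So $a\mapsto a'$ respects the relations in (i), with the possible exception of $(-1)(-1)=1$. That one follows from $2\cdot(-1)=-2$ and $(-2)(-1)=2$. The remaining elements of $A'$ are determined as coordinates of intersection points.

The surfaces $X_u=X(\cA_u)$ form a smooth projective family over the connected space $U(\CC)$, so they are all diffeomorphic. By Theorem \ref{thm!grid}, they are exactly the compact complex surfaces of their homotopy type. Homotopy type is constant on connected components of the moduli space. Thus the image of $U_\CC$ is a connected component $\mathfrak M$, and it is irreducible.

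\subsubsection{The moduli map is birational}
Let $D_u\subset Y_u=Y(\cA_u)$ be the branch divisor. We claim that any isomorphism $(Y_u,D_u)\to(Y_{u'},D_{u'})$ is induced by the identity of the plane or by the exchange of $x$ and $y$.

The line at infinity contains exactly two multiple points. Every other line contains at least three. For the oblique lines this is immediate. The line $x=a$ contains its point at infinity, the point $(a,a)$, and a further multiple point among $(a,1)$, $(a,1-a)$ and $(-1,-2)$. The horizontal lines are similar, since the arrangement is symmetric in $x$ and $y$.

So the $(-1)$-curves in $D_u$ are the exceptional curves and the line at infinity, and the latter is the only one which meets two others. Our isomorphism therefore descends to an affine transformation preserving the pair of coordinate directions. It fixes the origin, which is the only point on more than two oblique lines. It preserves $x+y=1$, which is the only oblique line missing the origin. This proves the claim.

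It follows that the Galois group of $X_u\to Y_u$ has index at most $2$ in its normaliser in the finite group $\Aut X_u$. Hence it is a Sylow $7$-subgroup. If $X_u\cong X_{u'}$, then by Sylow's theorem some isomorphism identifies the two Galois groups, and so descends to the pairs. By the claim, $u(A_0)=u'(A_0)$.

For very general $u$, the homomorphism $u$ is injective. Then $u'$ is injective too, since its image has the same transcendence degree. Thus $u^{-1}u'$ defines an automorphism of $k$ preserving $A_0$, and $u=u'$ by (ii). So the very general fibre of $U_\CC\to\mathfrak M_{\mathrm{red}}$ is one point, and the map is birational. This completes the proof of Theorem \ref{thm!moduli}.\qed

\end{document}
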